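\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BL}{\mathbb L}
\newcommand{\BV}{\mathbb V}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fc}{\mathfrak c}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fj}{\mathfrak j}
\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\Fq}{\mathfrak q}
\newcommand{\Fr}{\mathfrak r}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\Fv}{\mathfrak v}
\newcommand{\sff}{\mathsf f}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
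\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Fundamental lemma in arbitrary rank]{Fundamental Lemma for Symmetric Varieties of Classical Types in Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis' transfer operator compares the relative trace formula of a rank one spherical variety with the Kuznetsov formula, and Z. Li proved its fundamental lemma for classical types. We pass to arbitrary rank $r$ for the three families $\GL_n/\GL_r\times\GL_{n-r}$, $\Sp_{2n}/\Sp_{2r}\times\Sp_{2n-2r}$ and $\SO_{2n}/\GL_n$, whose dual group is $\Sp_{2r}$. We construct a transfer operator from the Kuznetsov formula of $\SO_{2r+1}$ to $X\times X/G$. It is an explicit oscillatory integral, which is Sakellaridis' formula when $r=1$. We prove its fundamental lemma for the whole Hecke algebra, with the exact $L$-value and constant. In general the $L$-value appears through its inverse, which is a Hecke operator. For $\GL_{2r}$ and $\GL_{2r+1}$ we also match the non-standard basic vector itself with the unit element.
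\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The relative trace formula of a spherical $G$-variety $X$ is a distribution on $X\times X/G$. According to \cite{SV17}, its spectrum should be controlled by a dual group $G_X^\vee$ and an $L$-value $L_X$. Y. Sakellaridis proposed to prove this by a comparison with the Kuznetsov formula of the group $G_X$ dual to $G_X^\vee$. The two geometric sides do not match orbit by orbit, and are related by an integral operator. He found this operator for the torus period on $\PGL_2$ in \cite{Sak13a}, and for all split affine homogeneous varieties of rank one in \cite{Sak21}. W.~T. Gan and X. Wan \cite{GW21} related it to the theta correspondence for orthogonal groups. Z. Li \cite{Li25} then proved the fundamental lemma, for the whole Hecke algebra, for the rank one varieties of classical types.

There are also comparisons with the Kuznetsov formula in which one of the two copies of $X$ is replaced by a Whittaker model; see \cite{FJ96,MR04,MWZ23}. These do match orbit by orbit, but they do not involve the quotient $X\times X/G$. For the Shalika period, Z. Mao and C. Wan \cite{MW26} recently proved the corresponding fundamental lemma in every rank.

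In this paper we treat $X\times X/G$ itself, in arbitrary rank, for three families of symmetric varieties. Two of them specialize in rank one to the types $A_n$ and $C_n$ of \cite{Li25}. The link between the two kinds of comparison is a stable integral, which carries Whittaker coinvariants of any smooth representation to its coinvariants under the symmetric subgroup. We show that on unramified vectors this map is essentially multiplication by $L_X^{-1}$. The theorem of Mao and Wan is an essential input.

Several of the ideas have precedents. In the group case the stable integral and its unramified computation are due to E. Lapid and Z. Mao \cite{LM15}. Our proof of stability uses the compact subgroups of \cite{MWa87}. The descent to a Levi subgroup is a local form of a reduction that goes back to \cite{JR92}; compare \cite{Wan25}. The Weil representation is used as in \cite{MR04,GW21,Li25}. The Plancherel formula of Section \ref{sec_sph} has the shape given by the general theory of \cite{Sak13b}, and special cases are treated in \cite{Off04,MR09,CZ23}. We prove it directly, to cover all three families and every odd residue characteristic.

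\subsection{Relative trace formulae and fundamental lemmas}

Let $F$ be a $p$-adic field with ring of integers $\Fo$ and residue field of odd order $q$. Let $r\ge1$ and $n=2r+d$ with $d\ge0$. We consider the following split varieties $X=G/H$ of rank $r$. In type D we require $d\le 1$.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{|c|c|c|c|c|c|}
\hline
 & X & s_0 & s_1 & s_2 & \Fc(\sigma)\\ \hline
\mathrm A & \GL_n/\GL_r\times\GL_{n-r} & 1 & \frac{d+1}2 & \frac{d+1}2 & (\sigma,q^{\frac{d-1}2},q^{\frac{d-3}2},\dots,q^{\frac{1-d}2})\\ \hline
\mathrm C & \Sp_{2n}/\Sp_{2r}\times\Sp_{2n-2r} & 2 & d+\frac32 & d+\frac12 & (q^{\frac12}\sigma,q^{d},q^{d-1},\dots,q)\\ \hline
\mathrm D & \SO_{2n}/\GL_n & 2 & d+\frac12 & d+\frac12 & (q^{\frac12}\sigma)\text{ or }(q^{\frac12}\sigma,1)\\ \hline
\end{array}
\]
In each case $G_X^\vee=\Sp_{2r}(\BC)$ and $G_X=\SO_{2r+1}$. The last column attaches a Satake parameter of $G$ to the list $\sigma=(z_1^{\pm1},\dots,z_r^{\pm1})$ of eigenvalues of an element of $G_X^\vee$. It defines a homomorphism of spherical Hecke algebras
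\[
\lambda_X:\CH(G)\to\CH(G_X)=\BC[G_X^\vee]^{G_X^\vee},\qquad \lambda_X(h)(\sigma)=\widehat h(\Fc(\sigma)),
\]
which is surjective (Lemma \ref{lem_cyclic}). Write $\wedge^2\Std=\wedge_0^2\oplus1$, and put
\begin{align*}
L_X&=L(\Std,s_1)L(\Std,s_2)L(\wedge_0^2,s_0),\\
Z_X&=\prod_{i=2}^r\zeta_F(is_0)\prod_{i=0}^{r-1}\zeta_F(s_1+s_2+is_0),\qquad C_X=\frac{\tau(X)Z_X}{\tau(G_X)},
\end{align*}
where $\tau(Y)=q^{-\dim Y}\#Y(\mathbb F_q)$. The function $L_X^{-1}$ is a polynomial, so we may choose $p_X\in\CH(G)$ with $\lambda_X(p_X)=L_X^{-1}$.

Let $\pi:X\to X\sslash H=X\times X\sslash G$ be the quotient map, and let $\CS(X\times X/G)$ be the space of push-forwards of Schwartz measures. Let $\Phi_0=1_{X(\Fo)}$, and let $\ud x$ be the invariant measure giving $X(\Fo)$ volume $\tau(X)$. The basic measure $\BL_X^\circ$ and its Hecke translates are
\[
h\star\BL_X^\circ=\tau(X)^{-1}\pi_*\big((h\star\Phi_0)\ud x\big).
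\]
On the Kuznetsov side, let $f^\circ$ be the standard basic measure on $A_X=(F^\times)^r$; see \eqref{eq_kuz}. Expand $L_X=\sum_{j\ge0}L_j$, where $L_j$ comes from the $j$-th symmetric power of $\Std\oplus\Std\oplus\wedge^2_0$. The non-standard basic vector is the series $f_{L_X}=\sum_jL_j\star f^\circ$.

For $r=1$, the operator of \cite[Theorem 1.3.1]{Sak21} is the multiplicative convolution
\begin{equation}\label{eq_sak}
f\mapsto(\psi(\cdot)\ud\cdot)\star(|\cdot|^{s_1-s_2}\psi(\cdot)\ud\cdot)\star(|\cdot|^{s_1-\frac12}f).
\end{equation}
In types A and C, \cite[Theorems 1.3 and 1.7]{Li25} state that it sends $\lambda_X(h)\star f_{L_X}$ to $C_X\,h\star\BL_X^\circ$.

Our first result generalizes \eqref{eq_sak}. In Section \ref{sec_pre} we define a space $\CS_r$ of measures on $A_X$, which depends only on $r$ and contains all Schwartz measures and all Hecke translates of $f^\circ$. We also define a unipotent subgroup $U\subset G$ with a character $\psi$, and points $x_t$, $t\in A_X$, representing the generic $U$-orbits on $X$.

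\begin{thm}\label{thm_tr}
Definition \ref{dfn_T} gives a linear operator $\CT:\CS_r\to\CS(X\times X/G)$ with the following properties.
\begin{enumerate}
\item Let $n>2r$. For a Schwartz measure $f$ on $A_X$ and a test function $\varphi$,
\[
\langle\CT f,\varphi\rangle=\int^*_{(U\cap H)\backslash U}\int_{A_X}\varphi\big(\pi(ux_{-1/(2\xi)})\big)\prod_{i=1}^r|\xi_i|^{s_1-\frac12+(s_0-1)(r-i)}\,f(\mathrm d\xi)\,\psi^{-1}(u)\ud u.
\]
The outer integral stabilizes along the compact subgroups $U_k$ of Section \ref{ssec_stable}. For $n=2r$, the operator with this kernel is preceded by the operator induced by the Fourier transform on $\Mat_r$; see \eqref{eq_tube}.
\item If $r=1$ and $X$ is of type A or C, then $\CT$ agrees with \eqref{eq_sak} on Schwartz measures.
\end{enumerate}
\end{thm}

Our main result is the fundamental lemma for this operator.

\begin{thm}\label{thm_main}
Let $X$ be any variety in the table, of any rank $r$, and let $h\in\CH(G)$.
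\begin{enumerate}
\item We have
\[
\CT(\lambda_X(h)\star f^\circ)=C_X\cdot(h\star p_X)\star\BL_X^\circ.
\]
\item If $G=\GL_{2r}$ or $\GL_{2r+1}$, then moreover
\[
\CT(\lambda_X(h)\star f_{L_X})=C_X\cdot h\star\BL_X^\circ.
\]
Here $\CT$ is applied term by term, and the resulting series converges absolutely, in total variation, on every compact set.
\end{enumerate}
\end{thm}

\begin{rmk}
Identity (1) is identity (2) with $h$ replaced by $h\star p_X$. It involves only standard test measures, and it computes $\CT$ on all of $\CH(G_X)\star f^\circ$. The factor $L(\wedge_0^2,s_0)$ is invisible in rank one. Outside the cases in (2), we do not claim that $\CT$ can be applied to $f_{L_X}$ term by term. We also do not prove the higher rank analogue of the bijectivity in \cite[Theorem 1.3.1]{Sak21}, which would require a description of the whole enlarged space of test measures.
\end{rmk}

\subsection{The organization of the paper}

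Section \ref{sec_pre} introduces the test measures and the geometry of $X$. Section \ref{sec_tr} constructs $\CT$ and proves Theorem \ref{thm_tr}. Section \ref{sec_sph} proves the unramified Plancherel formula. Theorem \ref{thm_main} is proved in Section \ref{sec_fl}.

\subsection{Notations}
\begin{itemize}
\item $\varpi$ is a uniformizer, $\psi$ is a character of $F$ of conductor $\Fo$, and $\zeta_F(s)=(1-q^{-s})^{-1}$. We identify varieties with their $F$-points. $\CF(Y)$ is the space of Schwartz functions on $Y$, and $(g\Phi)(y)=\Phi(g^{-1}y)$.
\item On $A_X$ we use $\ud^\times t=\prod\ud t_i/|t_i|$. All other Haar measures give volume one to the integral points. We write $\int\cdot\ud\sigma$ for integration over a maximal compact subgroup of $G_X^\vee$ with its probability measure.
\item $K=G(\Fo)$, $h\star v=\int h(g)gv\ud g$, and $\widehat h$ is the Satake transform. If $a$ normalizes a unipotent group $R$, then $\delta_R(a)=|\det(\mathrm{Ad}\,a\mid\mathrm{Lie}\,R)|$.
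\item $N_m\subset\GL_m$ is the upper unitriangular group, with the character $\psi(u)=\psi(\sum u_{i,i+1})$, and $w_m$ is the antidiagonal permutation matrix.
\item For a smooth representation $\CV$, we denote coinvariants by $\CV_H$ and $\CV_{N,\psi}$, and the class of $v$ in $\CV_H$ by $[v]$.
\end{itemize}

\section{Preliminaries}\label{sec_pre}

\subsection{Test measures for the Kuznetsov formula}

Realize $G_X$ by the form $\sum x_iy_i+z^2$ in the coordinates $(x_1,\dots,x_r,z,y_r,\dots,y_1)$. Its upper unipotent subgroup carries the character $\psi(u)=\psi(\sum_{i<r}u_{i,i+1}-\frac12u_{r,r+1})$. Identify $\xi\in A_X$ with $\diag(\xi_1,\dots,\xi_r,1,\xi_r^{-1},\dots,\xi_1^{-1})$, and put $\delta(\xi)=\prod|\xi_i|^{2r-2i+1}$ and $\mathbf w=(-1)^rw_{2r+1}$. For $h\in\CH(G_X)$ define
\begin{equation}\label{eq_kuz}
h\star f^\circ=\frac{\delta(\xi)}{\tau(G_X)}\iint h(u_1\mathbf w\xi u_2)\psi^{-1}(u_1u_2)\ud u_1\ud u_2\cdot\ud^\times\xi.
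\end{equation}
For $r=1$ this is the normalization used for $\PGL_2$ in \cite{Li25}.

Let $S\subset\GL_{2r}$ be the Shalika subgroup. Its elements are $s=\sm{1&B\\0&1}\sm{a&0\\0&a}$, and $\psi(s)=\psi(\tr B)$. Let $\CW$ be the space of smooth functions $W$ on $\GL_{2r}$, compactly supported modulo $N_{2r}$, with $W(ug)=\psi^{-1}(u)W(g)$. For $y\in A_X$ put
\begin{align*}
\Sh_y(W)&=\delta(y)^{-\frac12}\int_SW\left(\sm{0&\diag(y)w_r\\1&0}s\right)\psi(s)\ud s,\\
f_W&=\tau(G_X)^{-1}\delta(\xi)^{\frac12}\,\Sh_{-1/\xi}(W)\ud^\times\xi,\qquad \CS_r=\{f_W:W\in\CW\}.
\end{align*}
The double cosets occurring here are the free $N_{2r}$-orbits that make up a Zariski open subset of the quasi-affine variety $\GL_{2r}/S$. They are closed, so the integrals converge, and $\CS_r$ contains all Schwartz measures on $A_X$.

\begin{thm}[Theorem A in \cite{MW26}]\label{thm_MW}
For $h\in\CH(\GL_{2r})$ put $W_h(g)=\int_{N_{2r}}h(ug)\psi(u)\ud u$, and let $\overline h\in\CH(G_X)$ be the restriction of $\widehat h$ to $\Sp_{2r}(\BC)$. Then $f_{W_h}=\overline h\star f^\circ$.
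\end{thm}

To pass to the notation of \cite{MW26}, invert the variable and use the invariance of $h$ under $\sm{0&1\\1&0}$ and $\sm{\pm1&0\\0&1}$. Their coordinate is $(-1)^r\xi$.

We will need the following density statement.

\begin{lem}\label{lem_dense}
Let $Y$ be a quasi-affine homogeneous $\GL_m$-variety, and let $\CV$ be the space of Schwartz sections of an equivariant complex line bundle on it. Let $Y^\circ$ be a non-empty Zariski open $N_m$-stable subset on which $N_m$ acts freely. If $v\in\CV$ satisfies $\int_{N_m}\psi^{-1}(u)(uv)(y)\ud u=0$ for all $y\in Y^\circ$, then $v$ maps to zero in $\CV_{N_m,\psi}$.
\end{lem}

\begin{proof}
Let $Q$ be the mirabolic subgroup. The bottom piece of the Bernstein--Zelevinsky filtration \cite[\S3.5]{BZ77} is a $Q$-submodule $\mathrm{ind}_{N_m}^Q(\psi)\otimes\CV_{N_m,\psi}$ of $\CV$ with the same $(N_m,\psi)$-coinvariants as $\CV$. So there is a $Q$-submodule $\CV_1$ whose image in $\CV_{N_m,\psi}$ is spanned by the class of $v$. We show that $\CV_1=0$.

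Let $N^{(j)}\subset N_m$ consist of the matrices whose upper left $j\times j$ block is the identity. Put $I_j(v',y)=\int_{N^{(j)}}\psi^{-1}(u)(uv')(y)\ud u$. By hypothesis $I_1$ vanishes on $\CV_1\times Y^\circ$. Suppose that $I_j$ does, with $j<m$. We have $N^{(j)}=N^{(j+1)}\rtimes F^j$, and $c\mapsto I_{j+1}(cv',y)$ is a Schwartz function on $F^j$. For $g\in\GL_j\subset Q$, its Fourier transform at the last row of $g$ is a non-zero multiple of $I_j(gv',gy)$. This vanishes when $gy\in Y^\circ$, hence for a dense set of $g$. So $I_{j+1}$ vanishes on $\CV_1\times Y^\circ$. The case $j=m$ says that the elements of $\CV_1$ vanish on the dense set $Y^\circ$.
\end{proof}

\subsection{Involutions, gradings and the open orbit}\label{ssec_geom}

Let $\BV$ be the standard representation of $G$. It has a basis $e_1,\dots,e_n$ in type A. In types C and D it has a basis $e_{\pm1},\dots,e_{\pm n}$, made of dual bases of two Lagrangians. Let $T$ be the diagonal torus and $\BV_j=\langle e_1,\dots,e_j\rangle$. Let $TN$ be the Borel subgroup fixing all $\BV_j$. Put
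\[
m=\min(n,2r+1),
\]
and let $P=MV$ be the standard parabolic with Levi subgroup $M=\GL_m\times\GL_1^{n-m}$.

We regard $X$ as a $G$-conjugacy class of involutions of $\BV$, self-adjoint in type C and skew-adjoint in type D. The base point $x_0$ is diagonal: for $1\le i\le n$, we have $x_0e_i=e_i$ if $m-i$ is positive and odd, and $x_0e_i=-e_i$ otherwise. Its stabilizer $H$ contains $T$. Write $\Fg=\Fh\oplus\Fq$, where $\Fq$ anticommutes with $x_0$. We denote the conjugation action by $(g,x)\mapsto gx$.

Since $q$ is odd, integral unipotent elements have integral unipotent square roots. Applying this to the product of two involutions gives the following fact.
\begin{equation}\label{eq_integral}
\parbox{0.85\textwidth}{A block triangular element of $X$ is conjugate to its block diagonal part by a block unipotent element of $G$, which can be taken integral if the given element is integral.}
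\end{equation}

Let $\gamma_U$ be the cocharacter of $T$ with weight $m+1-2i$ on $e_i$ for $1\le i\le m$, and weight $0$ for $m<i\le n$. Let $LU$ be the parabolic it defines. Then $U\cap M=N_m$. Choose a cocharacter $\gamma_V$ of the center of $M$ whose weights on $\Fv$ are even and so large that $\gamma_N=\gamma_U+\gamma_V$ is positive on $\Fn$. All weights of $\gamma_U$ and $\gamma_N$ on $\Fg$ are even.

Let $\sff\in\mathfrak{gl}_m\subset\Fg$ be the shift $e_i\mapsto e_{i+1}$, $e_m\mapsto0$. It lies in $\Fq$ and has weight $-2$ for $\gamma_U$ and $\gamma_N$. Normalize the trace form so that $\langle\sff,Y\rangle=\sum_{i<m}Y_{i,i+1}$. It is perfect on $\Fg(\Fo)$. The formula $\psi(\exp Y)=\psi(\langle\sff,Y\rangle)$ defines characters of $U$ and $N$, trivial on their intersections with $H$.

For $t\in A_X$ let $a_t=\diag(t_1,\dots,t_r,1,\dots,1)\in\GL_m$. Let $x_t\in\GL_mx_0$ be the involution with
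\[
e_i\mapsto t_i^{-1}e_{m+1-i},\qquad e_{m+1-i}\mapsto t_ie_i\qquad(1\le i\le r),
\]
and $e_j\mapsto-e_j$ for the other $j>0$. Then $x_t=a_tx_1$.

For $j\le r$, let $\Delta_j(x)$ be the minor of $x$ from the $s_0j$ basis vectors of highest $\gamma_U$-weight to the $s_0j$ of lowest weight. All $\Delta_j(x)$ are non-zero exactly when the flag defining $U$ is opposite to its image under $x$. In that case a unique element of $U$ conjugates $x$ to an involution reversing the grading, that is, to some $x_t$. So this open set is $X^\circ=\bigsqcup_tUx_t\cong U\times A_X$, and
\begin{equation}\label{eq_open}
\begin{gathered}
|\Delta_j(ux_t)|=|t_1\cdots t_j|^{-s_0},\qquad \ud x=\delta_U^{-1}(a_t)\ud u\ud^\times t,\\
\delta_U^{\frac12}(a_t)=\prod_i|t_i|^{s_1+s_0(r-i)}.
\end{gathered}
\end{equation}
Conjugation by $x_t$ preserves $\Fv$, reverses $\gamma_U$-weights, and fixes the root spaces of $L$. Hence $U\cap V$ acts simply transitively on $Vx_t$, and $U\cap N$ acts simply transitively on $Nx_t$.

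\section{Transfer operators from stable integrals}\label{sec_tr}

\subsection{Stable integrals}\label{ssec_stable}

Let $R$ be $U$ or $N$, and let $\Fg=\bigoplus\Fg_j$ be the grading by $\gamma_R$. Put
\[
\Fk_k=\bigoplus_j\varpi^{k(1-j)}\Fg_j(\Fo).
\]
This lattice is conjugate to $\varpi^k\Fg(\Fo)$. We have $[\Fk_k,\Fk_k]\subset\varpi^k\Fk_k$ and $\langle\sff,\Fk_k\rangle\subset\varpi^{-k}\Fo$. So for large $k$, $K_k=\exp\Fk_k$ is a compact open subgroup, with a character $\psi_k(\exp Y)=\psi(\langle\sff,Y\rangle)$. It factors as $K_k=R_kK_k^-$ according to $j>0$ and $j\le0$. The groups $R_k$ increase to $R$, the groups $K_k^-$ shrink to $1$, and $\psi_k$ is trivial on $K_k^-$.

\begin{lem}\label{lem_stable}
Let $(R,J)$ be one of $(U,H)$, $(N,H)$, $(U,N)$. Put $\psi_H=1$ and $\psi_N=\psi$. There is $k_0$ with the following property. If $\CV$ is a smooth representation of $G$, $\ell\in\mathrm{Hom}_J(\CV,\psi_J)$, $k\ge k_0$, and $v\in\CV$ is fixed by $K_k^-$, then
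\[
I_l=\vol(R_l\cap J)^{-1}\int_{R_l}\psi^{-1}(u)\ell(uv)\ud u
\]
is independent of $l\ge k$.
\end{lem}

\begin{proof}
We first claim that the map
\begin{equation}\label{eq_inj}
(\Fr/\Fr\cap\Fj)(\Fo)\to\mathrm{Hom}(\Fj(\Fo),\Fo),\qquad Y\mapsto\langle\sff,[Y,\cdot]\rangle
\end{equation}
is injective modulo $\varpi$. Let $\overline\Fv$ be opposite to $\Fv$. Since $\mathrm{ad}\,\sff$ maps $\Fq$ to $\Fh$ and preserves $\overline\Fv$, it suffices to show that it is injective on $\Fu$ and on $\Fv\cap\Fq$ over the residue field. The first assertion holds because the centralizer of $\sff$ in $\mathrm{End}(\BV)$ has non-positive $\gamma_U$-weights, as one sees from the Jordan blocks.

For the second, $\Fv$ is a sum of trivial $\mathfrak{gl}_m$-modules, copies of $F^m$, and one copy of $\Sym^2F^m$ in type C or of $\wedge^2F^m$ in type D. In any characteristic, the kernel of $\sff$ on $F^m$ is spanned by $e_m$. Its kernel on the tensor square is spanned by the vectors $\sum_{a=0}^l(-1)^ae_{m-a}\otimes e_{m-l+a}$, $0\le l<m$. These are symmetric for even $l$ and alternating for odd $l$. By the signs of $x_0$, the kernel on $\Fv$ therefore lies in $\Fh$. This proves the claim.

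It suffices to show $I_{k+1}=I_k$. Averaging $v$ over $R_k$ against $\psi^{-1}$ changes neither side, so we may assume that $K_k$ acts on $v$ by $\psi_k$. Let $u=\exp Y\in R_{k+1}$. Then $Y\in\varpi^{-j_0}\Fk_k$, where $j_0$ is the largest weight. By the Campbell--Hausdorff formula, if $k_0$ is large then $u$ normalizes $K_k$, and $K_k$ acts on $uv$ by
\[
\exp Z\mapsto\psi(\langle\sff,Z\rangle-\langle\sff,[Y,Z]\rangle).
\]
Suppose $\ell(uv)\ne0$. Since $\psi_J=\psi_k$ on $\exp(\Fj\cap\Fk_k)$, we get $\langle\sff,[Y,\Fj\cap\Fk_k]\rangle\subset\Fo$. Applying \eqref{eq_inj} in each degree gives $Y\in\Fr\cap\Fj+\Fr\cap\Fk_k$. By Campbell--Hausdorff again, $u\in(R_{k+1}\cap J)R_k$. On this set the integrand equals $\ell(v)$. Hence $I_{k+1}=\vol(R_k)\vol(R_k\cap J)^{-1}\ell(v)=I_k$.
\end{proof}

For $R=U$ or $N$ and every smooth $\CV$ we thus obtain a functorial map
\[
\Theta_R:\CV_{R,\psi}\to\CV_H,\qquad \Theta_R(v)=\vol(R_k\cap H)^{-1}\int_{R_k}\psi^{-1}(u)[uv]\ud u\quad(k\gg0).
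\]

\subsection{Descent to $\GL_m$}

Let $x_*\in\GL_mx_0$ act on $\BV_m$ by $\diag(-1_{m-r},1_r)$. Its stabilizer in $\GL_m$ consists of the matrices $\diag(g_-,g_+)$. Such a matrix acts on $\Fv/\Fv_{x_*}$ with modulus $|\det g_+|^{b+c/2}|\det g_-|^{b-c/2}$, where
\[
(b,c)=\left(\tfrac{n-m}2,\ n-m\right),\quad\left(n-\tfrac m2,\ 2n-m-2r\right),\quad\left(\tfrac m2-1,\ 2r-m\right)
\]
in types A, C, D respectively. Note that $c=0$ if $m$ is even. Let $\CF_c$ be the space of smooth functions $\phi$ on $\GL_m$, compactly supported modulo this stabilizer, with
\[
\phi(g\diag(g_-,g_+))=|\det g_-/\det g_+|^{c/2}\phi(g).
\]
Let $\phi_0\in\CF_c$ be equal to $1$ on $\GL_m(\Fo)$ and supported over $\GL_m(\Fo)x_*$. Choose $g_1\in\GL_m(\Fo)$ with $g_1x_*=x_1$. Define $\rho:\CF(X)\to\CF_c$ and the Kloosterman integrals by
\[
\rho\Phi(g)=|\det g|^b\int_{V/V_{x_*}}\Phi(gvx_*)\ud v,\qquad
\Kl_t(\phi)=\delta_{N_m}^{-\frac12}(a_t)\int_{N_m}\phi(ua_tg_1)\psi(u)\ud u.
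\]
Counting roots gives $\delta_U^{-1/2}\delta_{U\cap V}=\delta_{N_m}^{-1/2}|\det|^b$ on the elements $a_t$. Hence
\begin{equation}\label{eq_KlN}
\Kl_t(\rho\Phi)=\delta_U^{-\frac12}(a_t)\int_{U\cap N}\Phi(ux_t)\psi(u)\ud u.
\end{equation}

By \eqref{eq_integral}, $\rho\Phi_0=\phi_0$. By the Iwasawa decomposition, $\rho(h\star\Phi_0)=h_M\star\phi_0$, where $h_M\in\CH(\GL_m)$ is
\[
h_M(g)=|\det g|^b\int_{\GL_1^{n-m}}\int_Vh(gzv)\,|\det(\mathrm{Ad}\,z\mid\Fv\cap\Fq)|\ud v\ud z.
\]
In the three types, $\widehat h_M(y)$ equals
\[
\widehat h(y,q^{\frac{d-3}2},\dots,q^{\frac{1-d}2}),\qquad \widehat h(q^{\frac12}y,q^{d-1},\dots,q),\qquad\widehat h(q^{\frac12}y),
\]
with $n-m$ entries after $y$. Therefore
\begin{equation}\label{eq_hM}
\lambda_X(h)(\sigma)=\widehat h_M(\sigma)\quad(m\text{ even}),\qquad\lambda_X(h)(\sigma)=\widehat h_M(\sigma,q^{c/2})\quad(m\text{ odd}).
\end{equation}

\begin{prp}\label{prp_desc}
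The map $\rho$ induces an isomorphism $\CF(X)_{N,\psi}\cong(\CF_c)_{N_m,\psi}$. The function $\Kl(\rho\Phi)$ on $A_X$ determines the class of $\Phi$ in $\CF(X)_{N,\psi}$.
\end{prp}

\begin{proof}
The second assertion follows from the first and Lemma \ref{lem_dense}. The orbit $Px_0$ is closed, and $\rho$ identifies $\CF(Px_0)_V$ with $\CF_c$. By exactness of twisted Jacquet functors and the localization principle \cite[\S6]{BZ76}, it suffices to show that $x\in Px_0$ whenever $\psi$ is trivial on the stabilizer $N_x$.

For such $x$ we have $\sff\in\Fn^\perp+\Fg_x^\perp$. So some $Y\in\sff+\mathrm{Lie}(TN)$ anticommutes with $x$. This $Y$ preserves $\BV_m$, with cyclic vector $e_1$, so it has rank at least $m-1$ there. Let $\BV^+$ be the $+1$-eigenspace of $x$. The rank of $Y$ is at most $2\dim\BV^+$, and equality forces $\BV^+\subset Y\BV$.

\emph{Type A.} We may assume $n>m$, so $m=2r+1$. Then equality holds, and $\BV^+\subset Y\BV=Y\BV_m\subset\BV_m$. Hence $x\in Px_0$.

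\emph{Types C and D.} For every $j$, the form $(v,w)\mapsto\langle xY^jv,w\rangle$ is alternating. Since $e_1$ is cyclic, $x\BV_m\subset\BV_m^\perp$.

Suppose $n=m$. Then $x$ preserves $\BV_m$. In type C its $+1$-eigenspace there has dimension $r$. In type D the rank of $Y$ shows that the two eigenspaces in $\BV_m$ differ in dimension by at most one. The parity of $\dim(\BV^+\cap\BV_m)$ is constant on $X$, so this dimension is again $r$. Thus $x\in Px_0$ by \eqref{eq_integral}.

Suppose $n>m$, so we are in type C and $m=2r+1$. Then $Y$ has rank at least $2r$ on both $\BV_m$ and $\BV/\BV_m^\perp$, and rank at most $4r$ on $\BV$. Hence $\BV^+\subset Y\BV$ and $Y\BV\cap\BV_m^\perp=Y\BV_m$. It follows that $(1+x)\BV_m\subset\BV^+\cap\BV_m^\perp\subset\BV_m$. So $x$ preserves $\BV_m$ and $\BV_m^\perp$, and acts by $-1$ on $\BV_m^\perp/\BV_m$. Again $x\in Px_0$.
\end{proof}

We may therefore define an operator on the space of functions $\Kl(\CF_c)$ by
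\[
\CT_X\big(\Kl(\rho\Phi)\big)=\pi_*\big(\Theta_N(\Phi)\ud x\big)\in\CS(X\times X/G).
\]
It has a simpler description in terms of $U$. Put $\Kl_t^U(\Phi)=\delta_U^{-1/2}(a_t)\int_U\Phi(ux_t)\psi(u)\ud u$.

\begin{prp}\label{prp_kernel}
For $\Phi\in\CF(X)$ we have $\Kl^U(\Phi)\in\Kl(\CF_c)$ and $\CT_X(\Kl^U(\Phi))=\pi_*(\Theta_U(\Phi)\ud x)$. In particular, for $E\in\CF(A_X)$ and large $k$,
\begin{equation}\label{eq_kernel}
\langle\CT_XE,\varphi\rangle=\int_{(U_k\cap H)\backslash U_k}\int_{A_X}\varphi(\pi(ux_t))\,\delta_U^{-\frac12}(a_t)E(t)\,\psi^{-1}(u)\ud^\times t\ud u.
\end{equation}
\end{prp}

\begin{proof}
Let $K_k$ be the group attached to $U$. After averaging over $U_k$ for a large $k$, we may assume that $K_k$ acts on $\Phi$ by $\psi_k$. For a sum $\mathfrak s$ of root spaces, let $|\mathfrak s|$ be the volume of $\mathfrak s\cap\Fk_k$. Apply Lemma \ref{lem_stable} to $(U,N)$ with the functional \eqref{eq_KlN}, and to $(U,H)$. We get
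\[
\Kl^U(\Phi)=|\Fu\cap\overline\Fv|\,\Kl(\rho\Phi),\qquad\Theta_U(\Phi)=|\Fu\cap\Fq|\,[\Phi].
\]
The element $z=\gamma_V(\varpi)^{-k}\in H$ conjugates $(K_k,\psi_k)$ to the pair attached to $N$. With $\kappa=|\det(\mathrm{Ad}\,z\mid\Fv\cap\Fq)|$, the lemma for $(N,H)$ gives
\[
\Theta_N(z\Phi)=\kappa\,|\Fn\cap\Fq|\,[\Phi],\qquad\text{while}\qquad\rho(z\Phi)=\kappa\,\rho\Phi.
\]
So it remains to see that $|\Fu\cap\Fq|=|\Fu\cap\overline\Fv|\,|\Fn\cap\Fq|$. After cancelling common roots, this reads
\[
|(\overline\Fv\cap\Fh)_{>0}|\cdot|(\Fv\cap\Fq)_{\le0}|=1,
\]
with subscripts referring to $\gamma_U$. We saw that $\mathrm{ad}\,\sff$ is injective on both spaces. So the form $\langle\sff,[\cdot,\cdot]\rangle$ puts degree $j$ of the first in duality with degree $2-j$ of the second. A root of degree $j$ contributes $q^{k(j-1)}$, and the contributions cancel.

For \eqref{eq_kernel}, take $\Phi(ux_t)=1_{U(\Fo)}(u)\delta_U^{1/2}(a_t)E(t)$ and use \eqref{eq_open}.
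\end{proof}

\subsection{The Weil representation}

Let $\GL_m$ act on $\CF(\Mat_{m\times2r})$ by
\[
(g\omega)(A)=|\det g|^{-r-c/2}\omega(g^{-1}A).
\]
In the block matrices below the rows have sizes $(m-r,r)$. Define
\[
\vartheta\omega(g)=|\det g|^{r+\frac c2}\int_{\GL_r}\left(\iint\omega\left(g\sm{0&C\\1&B}\sm{a&0\\0&a}\right)\psi(\tr B)\ud B\ud C\right)|\det a|^{m+c}\ud a.
\]
Put $\iota=\sm{0\\1_r}$. The inner integral is $|\det g|^{-r}|\det a|^{-m}\widetilde\omega(g\iota a,\,a^{-1}\,{}^t\iota g^{-1})$, where $\widetilde\omega$ is the Fourier transform in the last $r$ columns. The closed set of pairs $(A,A')$ with $A'A=1_r$ is a $\GL_r$-torsor over $\GL_mx_*$. So $\vartheta$ is a $\GL_m$-equivariant map to $\CF_c$. It sends the characteristic function $\omega_0$ of the integral matrices to $\phi_0$.

Let $\Omega=\CF(\Mat_{m\times2r})$ if $m$ is odd, and let $\Omega=\CF(\GL_{2r})$ if $m$ is even. For a matrix $g$, let $g^\sharp$ be $g$ with a zero row added on top if $m$ is odd, and $g$ itself if $m$ is even. For $\omega\in\Omega$ put
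\[
W_\omega(g)=|\det g|^{\frac{m+c}2}\int_{N_m}\omega(ug^\sharp)\psi(u)\ud u\qquad(g\in\GL_{2r}).
\]
Let $m$ be odd and $g$ be diagonal. The subdiagonal entries of $ug^\sharp$ are those of $g$, and the integral over the diagonal entries is a Fourier transform evaluated at $g^{-1}$. This shows that $W_\omega\in\CW$, and that $W_{\omega_0}$ is the function $W_1$ of Theorem \ref{thm_MW}. For both parities, every element of $\CW$ is obtained from some $\omega$ supported on the matrices whose last $2r$ rows are independent.

\begin{prp}\label{prp_weil}
For $\omega\in\Omega$, the function $\Kl(\vartheta\omega)$ depends only on $\Sh(W_\omega)$. If $m$ is odd, then $\Kl_t(\vartheta\omega)=\Sh_{2t}(W_\omega)$.
\end{prp}

\begin{proof}
If $m$ is even, $\vartheta$ factors equivariantly through the Schwartz sections
\[
g\mapsto\int_S|\det gs|^r\omega(gs)\psi(s)\ud s
\]
on $\GL_{2r}/S$. The regular orbital integrals of this section are non-zero multiples of the $\Sh_y(W_\omega)$. So the assertion follows from Lemma \ref{lem_dense}.

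We now derive two formulae valid for both parities. Write $n(Y)=\sm{1&Y\\0&1}$ and $\overline n(Z)=\sm{1&0\\Z&1}$ in $\GL_m$. For a suitable $g_1$ we have $a_tg_1=n(Y_t)\overline n(Z_t)a_t$. Here the non-zero off-diagonal entries of $n(Y_t)$ are $t_i$ in position $(i,m+1-i)$, and those of $\overline n(Z_t)$ are $-1/(2t_i)$ in position $(m+1-i,i)$. Put
\[
\Psi_{a,Y}(C)=\int\omega\left(n(Y)\sm{0&C\\1&B}\sm{a&0\\0&a}\right)\psi(\tr B)\ud B.
\]
For a Schwartz function $\Psi$ on $\Mat_{(m-r)\times r}$, let $\widehat\Psi(Z)=\int\Psi(C)\psi(-\tr ZC)\ud C$. Define the following integrals over $N_{m-r}\times N_r$:
\begin{align*}
O_y(\Psi)&=\iint\Psi\big(u_1(\diag(y)w_r)^\sharp u_2^{-1}\big)\psi(u_1)\psi(u_2)\ud u_1\ud u_2,\\
O'_t(\Psi)&=\iint\widehat\Psi(u_2Z_tu_1^{-1})\psi(u_1)\psi(u_2)\ud u_1\ud u_2.
\end{align*}
Writing $u\in N_m$ as $n(Y)\diag(u_1,u_2)$, we find
\begin{align*}
\Kl_t(\vartheta\omega)&=\frac{|\det a_t|^{c/2}}{\delta_{N_m}^{1/2}(a_t)\,\psi(n(Y_t))}\iint O'_t(\Psi_{a,Y})\,\psi(n(Y))|\det a|^{m+c}\ud Y\ud a,\\
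\Sh_y(W_\omega)&=\frac{|\det a_y|^{(m+c)/2}}{\delta^{1/2}(y)}\iint O_y(\Psi_{a,Y})\,\psi(n(Y))|\det a|^{m+c}\ud Y\ud a.
\end{align*}
In both formulae we first integrate over each set $|\det a|=q^j$, and then sum over $j$. On each such set the integrands have compact support in all the variables, which justifies the rearrangement.

Let $m$ be odd. Then $\psi(n(Y_t))=1$ and $\delta_{N_m}(a_t)=\delta(t)|\det a_t|$. So it suffices to prove
\[
O'_t(\Psi)=|\det a_t|^{r+1}O_{2t}(\Psi).
\]
As $u_1$ varies, $(1_r,0)u_1^{-1}$ runs over the affine space of matrices $D$ with $D_{ii}=1$ and $D_{ij}=0$ for $j<i$, and $\psi(u_1)=\psi(-\sum D_{i,i+1})$. Fourier inversion along this affine space gives, for $z\in\GL_r$,
\[
\int\widehat\Psi\big((z,0)u_1^{-1}\big)\psi(u_1)\ud u_1=|\det z|^{-r-1}\int\Psi\big(u_1(-z^{-1})^\sharp\big)\psi(u_1)\ud u_1.
\]
Take $(z,0)=u_2Z_t$. Then $-z^{-1}=\diag(2t)w_ru_2^{-1}$, and it remains to integrate over $u_2$.
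\end{proof}

Let $m$ be even and $\Psi\in\CF(\GL_r)$. Choose $\omega$ to be a product of $\Psi(C)$ and a suitable Schwartz function of $(a,Y,B)$. The two formulae in the proof show that the passage from $\Sh(W_\omega)$ to $\Kl(\vartheta\omega)$ is
\begin{equation}\label{eq_tube}
\delta^{-\frac12}(y)|\det a_y|^r\,O_y(\Psi)\ \longmapsto\ \delta^{-\frac12}(t)\,\psi(-t_r)\,O'_t(\Psi).
\end{equation}
This is the unfolding that relates Shalika periods to linear periods \cite{FJ93}.

\begin{dfn}\label{dfn_T}
For $f\in\CS_r$, choose $\omega\in\Omega$ with $f=f_{W_\omega}$, and put
\[
\CT f=\tau(G_X)^{-1}\,\CT_X\big(\Kl(\vartheta\omega)\big).
\]
\end{dfn}

\begin{proof}[Proof of Theorem \ref{thm_tr}]
The operator is well defined by Propositions \ref{prp_desc} and \ref{prp_weil}. Part (1) follows from Proposition \ref{prp_weil} together with \eqref{eq_open}, \eqref{eq_kernel} and \eqref{eq_tube}.

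For (2), the coordinate of \cite{Sak21} on $X\sslash H$ is $\pi(x)=\frac1{4s_0}\tr\big((1+x)(1+x_0)\big)$.

Let $n\ge3$. Then $(U\cap H)\backslash U\cong\Fu\cap\Fq$ is the space of diagonal $2\times2$ matrices $w$ in type A, and of all $2\times2$ matrices in type C. The character is $\psi(\tr w)$. For diagonal $w$, a computation in $\GL_3$ gives $\pi(\exp(w)x_t)=-\det w/(2t)=\xi\det w$. In type C this holds for all $w$, by invariance under the subgroup $\SL_2\times\SL_2$ of $L$ that fixes $x_0$ and $x_t$. So $\CT f$ is the multiplicative convolution of $|\cdot|^{s_1-1/2}f$ with $\det_*(\psi(\tr w)\ud w)$. In type A the latter is $(\psi(\cdot)\ud\cdot)\star(\psi(\cdot)\ud\cdot)$. In type C it is $(\psi(\cdot)\ud\cdot)\star(|\cdot|\psi(\cdot)\ud\cdot)$: on Mellin transforms, this is the factorization of the $\gamma$-factor of $\chi\circ\det$ into two Tate factors \cite{GJ72}. We obtain \eqref{eq_sak}.

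Let $n=2$. Then $(U\cap H)\backslash U\cong F$, with coordinate $\alpha$, and $\pi(ux_t)=\frac12+\frac\alpha{2t}$. Pair the first formula of Proposition \ref{prp_kernel} with $\psi(y\,\cdot)$, $y\neq0$. The integral over $\alpha$ localizes at $t=y/2$, and gives
\[
\langle\CT_XE,\psi(y\,\cdot)\rangle=|y|^{-s_1}\psi(y/2)E(y/2)
\]
for $E=\Kl^U(\Phi)$. Every $E\in\Kl(\CF_c)$ has this form, by the proof of that proposition read backwards. If $f=f_1(\xi)\ud\xi$, then \eqref{eq_tube} applies with $\Psi(C)=\tau(G_X)|C|^{-1}f_1(-1/C)$. Hence
\[
\langle\CT f,\psi(y\,\cdot)\rangle=|y|^{-s_1-\frac12}\int_F|C|^{-1}f_1(1/C)\psi(-C/y)\ud C.
\]
This is the Fourier transform of \eqref{eq_sak}, since $s_2=\frac12$.
\end{proof}

\section{Spherical functions}\label{sec_sph}

For a partition $\mu$ with at most $r$ parts, write $x(\mu)=x_t$ with $t=(\varpi^{\mu_1},\dots,\varpi^{\mu_r})$. Let $\Lambda\subset\BV$ be the standard lattice.

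\begin{lem}\label{lem_cartan}
We have $X=\bigcup_\mu Kx(\mu)$.
\end{lem}

\begin{proof}
The integral points form one $K$-orbit. If $x$ is not integral, let $l>0$ be minimal such that $x'=\varpi^lx$ is integral. Then $x'^2\equiv0$ modulo $\varpi$.

In type A, choose $v\in\Lambda$ with $x'v$ primitive. Then $v$ and $x'v$ are independent modulo $\varpi$. Choose an integral linear form $\ell$ with $\ell(v)=0$ and $\ell(x'v)=1$. The kernel of $(\ell,\ell\circ x')$ is an $x'$-stable complement to $\Fo v+\Fo x'v$ in $\Lambda$.

In types C and D, choose a rank two sublattice $E\subset\Lambda$ on which the alternating form $\langle\cdot,x'\cdot\rangle$ is perfect. Then $E\oplus x'E$ is unimodular and $x'$-stable, so it splits off. By Hensel's lemma we can replace $E$ by $(1+x'A)E$, for some $A\in\mathrm{End}(E)$, so that $E$ is isotropic.

In both cases we have split off a block of $x(\mu)$ with $\mu_1=l$, and we conclude by induction. In type D the resulting isometry has determinant one, because the stabilizer of $x$ in $\mathrm O_{2n}$ lies in $\SO_{2n}$.
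\end{proof}

Let $0<z_1\ll z_2\ll\dots\ll z_r\ll1$. Define a function on $X^\circ$ by
\[
e_z(ux_t)=\delta_U^{\frac12}(a_t)\prod_iz_i^{-\val t_i}.
\]
By \eqref{eq_open} it is a product of positive powers of the $|\Delta_j|$. Put $\ell_z(\Phi)=\int_X\Phi e_z\ud x$.

Choose a cocharacter $\eta$ of $T$ with weight $l_i$ on both $e_i$ and $e_{m+1-i}$, where $l_1>\dots>l_r>0$. On the remaining $e_j$, $j>0$, give it distinct positive weights smaller than $l_r$. It fixes every $x_t$. Let $M'V'$ be the parabolic it defines. The roots of $M'$ are $\pm(e_i-e_{m+1-i})$ for $i\le r$, where we denote weights by the corresponding basis vectors. Consider the Borel subgroups
\[
B'=T(M'\cap U)V',\qquad B_1=(B'\cap L)U.
\]
Let $\rho_L$ be half the sum of the roots of $B'\cap L$. The functional $\ell_z$ is $B_1$-equivariant. Its character is $\delta_{B_1}^{1/2}$ times a Weyl conjugate of $\Fc(\sigma)$, where $\sigma=(z_i^{\pm1})$. Hence
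\[
\widehat\Phi(z):=\ell_z(\Phi)/\ell_z(\Phi_0)\qquad\text{satisfies}\qquad\widehat{h\star\Phi}=\lambda_X(h)\widehat\Phi\qquad(\Phi\in\CF(X)^K).
\]

\begin{lem}\label{lem_cyclic}
The map $\lambda_X$ is surjective, $\CF(X)^K=\CH(G)\star\Phi_0$, and $\Phi\mapsto\widehat\Phi$ is an isomorphism $\CF(X)^K\cong\CH(G_X)$. The functions supported on $\bigcup_{|\mu|\le k}Kx(\mu)$ correspond to the symmetric polynomials of degree at most $k$ in the $z_i+z_i^{-1}$.
\end{lem}

\begin{proof}
Let $\widehat h_j$ be the trace of the $j$-th exterior power of the standard representation of $G^\vee$. In the standard representation, $\tr\Fc(\sigma)^j$ is a non-zero multiple of $\tr\sigma^j$ plus a constant. By Newton's identities, $\lambda_X(h_1),\dots,\lambda_X(h_r)$ freely generate $\CH(G_X)$. The monomials $\prod\lambda_X(h_j)^{a_j}$ with $\sum ja_j\le k$ are a basis of its part of degree at most $k$.

For $x\in Kx(\mu)$, the module $(\Lambda+x\Lambda)/\Lambda$ has length $s_0|\mu|$. This length changes by at most one if $\Lambda$ is replaced by a sublattice or overlattice of colength one. An element of the support of $h_j$ moves $\Lambda$ by at most $s_0j$ such steps. So $h_j$ raises $|\mu|$ by at most $j$.

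The above monomials in the $h_j$ therefore send $\Phi_0$ to linearly independent functions supported on $|\mu|\le k$. Their number is the number of partitions $\mu$ with $|\mu|\le k$ and at most $r$ parts. So they form a basis of the $K$-invariant functions with this support, and we conclude by Lemma \ref{lem_cartan}.
\end{proof}

\begin{prp}\label{prp_planch}
For $\Phi\in\CF(X)^K$ we have
\[
\Phi(x_0)=Z_X^{-1}\int\widehat\Phi(\sigma)L_X(\sigma)\ud\sigma.
\]
\end{prp}

\begin{proof}
Let $P_z$ be the $K$-average of $e_z$, normalized by $P_z(x_0)=1$. Then $\widehat\Phi(z)=\tau(X)^{-1}\int\Phi P_z\ud x$. By Lemma \ref{lem_cyclic}, each value $P_z(x)$ is a Laurent polynomial in $z$, invariant under the Weyl group $W_X$ of $\Sp_{2r}$.

\emph{Step 1.} We claim that there is a rational function $c_X$ such that, for all partitions $\mu$,
\begin{equation}\label{eq_exp}
P_z(x(\mu))=\delta_U^{\frac12}(a_{\varpi^\mu})\sum_{w\in W_X}c_X(wz)(wz)^{-\mu}.
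\end{equation}
We follow the method of \cite{Cas80,Sak13b}. Let $I$ be the Iwahori subgroup attached to $B_1$. For any smooth representation, the $I$-fixed vectors map isomorphically onto the $T(\Fo)$-fixed vectors of the Jacquet module along $B_1$. Under this map the center of the Iwahori--Hecke algebra acts by Weyl invariant polynomials in the normalized action of $T$, compatibly with the Satake isomorphism \cite{HKP10}.

For generic $z$ the parameter $\Fc(\sigma)$ has trivial stabilizer in the Weyl group of $G$. So on $\CF(X)^I$, integration against $P_z$ is a sum of $B_1$-equivariant distributions whose parameters are Weyl conjugates of $\Fc(\sigma)$. On the single $B_1$-orbit $X^\circ$, each of them is a multiple of some $e_{z'}$. If the multiple is non-zero then $z'\in W_Xz$, because $\lambda_X$ is surjective.

The minor $\Delta_j(x(\mu))$ is largest among the minors of its size. So $|\Delta_j|$ is constant on $Ix(\mu)$. Thus $Ix(\mu)\subset X^\circ$, and every $e_{z'}$ is constant on this set. Testing against its characteristic function gives \eqref{eq_exp} with some coefficients independent of $\mu$. They are determined by linear equations, so they are rational in $z$. The $W_X$-invariance of $P_z$ gives them the stated form.

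\emph{Step 2.} We compute $c_X$. The sign $\doteq$ means equality up to a non-zero factor independent of $z$. The torus $T$ acts on the points $x_t$ through a map $T\to A_X$, so $z^{\alpha^\vee}$ makes sense for a root $\alpha$ of $U$. Put
\[
y_\alpha=z^{\alpha^\vee}q^{-\langle\rho_L,\alpha^\vee\rangle},\qquad g_\alpha=\frac{1-q^{-1}y_\alpha}{1-y_\alpha}.
\]
Take $0<z_1\ll\dots\ll z_r\ll1$. Let $a\in T$ act on $e_i$ by $\varpi^{\mu_i}$ and on $e_{m+1-i}$ by $\varpi^{-\mu_i}$, so that $ax_1=x(2\mu)$. Let $\mu$ go to infinity along a regular dominant ray. The term $w=1$ dominates in \eqref{eq_exp}.

By the maximality of the minors, $e_z(kax_1)/e_z(ax_1)\le1$ for $k\in K$. Almost every $k$ has the form $p\overline u$, with $p\in LU$ and $\overline u$ in the opposite unipotent radical. Since $a^{-1}\overline ua\to1$, the ratio tends to $e_z(px_1)$. By bounded convergence and the Gindikin--Karpelevich formula \cite[Theorem 3.1]{Cas80},
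\[
c_X(z)\,\ell_z(\Phi_0)\doteq\prod_{\alpha\text{ in }U}g_\alpha.
\]

To compute $\ell_z(\Phi_0)$, write $\ell_z$ as an integral over $U\times A_X$ by \eqref{eq_open}. Let $\ell'_z$ be the same integral with $U\cap B'$ in place of $U$. As in Section \ref{ssec_geom}, $V'x_t=(V'\cap U)x_t$, so $\ell'_z$ is $B'$-equivariant. The remaining integration is the standard intertwining operator from $B'$ to $B_1$. So Gindikin--Karpelevich gives
\[
\ell_z(\Phi_0)=\ell'_z(\Phi_0)\prod_{\alpha\text{ in }U,\ \langle\alpha,\eta\rangle<0}g_\alpha.
\]

By \eqref{eq_integral}, integrating $\Phi_0$ along the $V'$-orbits gives a product of $r$ basic sections on $M'x_1\cong(\GL_2/\GL_1^2)^r$. Each is the function $\phi_0$ for $\GL_2$, with $c$ replaced by some $c'$. Only the root spaces joining the given block to the $\gamma_U$-weight zero part of $\BV$ distinguish the two eigenlines of $x_1$ in that block. Hence $c'$ is minus the trace of $x_1$ on that part, so $c'=d$, $2d$, $0$ in types A, C, D. Moreover $\delta_U^{-1/2}\delta_{V'\cap U}=\delta_{M'\cap U}^{-1/2}$ on the coroots of $M'$, so $z$ is not shifted.

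In one block, the conjugate of $\sm{0&t\\t^{-1}&0}$ by $\sm{1&v\\0&1}$ is integral exactly when $|t|=q^k\ge1$ and $v\in\pm t+\Fo$. For $k>0$ the section takes the values $q^{\pm kc'/2}$ on these two balls. Therefore
\[
\ell'_z(\Phi_0)\doteq\prod_{i=1}^r\Big(1+\sum_{k\ge1}q^{-\frac k2}(q^{\frac{kc'}2}+q^{-\frac{kc'}2})z_i^k\Big)=\prod_{i=1}^r\frac{1-q^{-1}z_i^2}{(1-q^{\frac{c'-1}2}z_i)(1-q^{-\frac{c'+1}2}z_i)}.
\]

The roots of $U$ with $\langle\alpha,\eta\rangle=0$ have $y_\alpha=z_i^2$. Those with $\langle\alpha,\eta\rangle>0$ have the following values $y_\alpha$, where $i<j$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l}
\mathrm A & z_iz_j^{\pm1} & q^lz_i,\quad l=\frac{1-d}2,\frac{3-d}2,\dots,\frac{d-1}2\\
\mathrm C & z_iz_j^{\pm1},\ q^{-1}z_iz_j^{\pm1} & q^{l-\frac12}z_i,\quad l=-d,\dots,d\\
\mathrm D & z_iz_j^{\pm1},\ q^{-1}z_iz_j^{\pm1} & q^{-\frac12}z_i,\quad 2d\text{ times}.
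\end{array}
\]
The products telescope. In all three types we obtain $c_X\doteq\beta^{-1}$, where
\[
\beta(z)=\prod_i\frac{1-z_i^2}{(1-q^{-s_1}z_i)(1-q^{-s_2}z_i)}\prod_{i<j}\prod_\pm\frac{1-z_iz_j^{\pm1}}{1-q^{-s_0}z_iz_j^{\pm1}}.
\]

\emph{Step 3.} By Weyl's integration formula, $L_X\ud\sigma$ corresponds to the measure
\[
|W_X|^{-1}\zeta_F(s_0)^{r-1}\beta(z)\beta(z^{-1})\ud z
\]
on the compact torus. By \eqref{eq_exp}, the integral of $P_z(x(\mu))$ against it is a multiple of the constant term of $z^{-\mu}\beta(z^{-1})$. This vanishes for $\mu\ne0$. For $\mu=0$ the integral is the total mass. Gustafson's integral \cite{Gus90}, with the base and two of the four parameters set to zero, states that
\[
\frac1{|W_X|}\int\beta(z)\beta(z^{-1})\ud z=\prod_{i=1}^r\frac{1-q^{-s_0}}{(1-q^{-is_0})(1-q^{-s_1-s_2-(i-1)s_0})}.
\]
So the total mass is $Z_X$, and the proposition follows.
\end{proof}

\section{The fundamental lemma}\label{sec_fl}

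\subsection{Matching of Hecke elements}

Put $L'=1$ if $m$ is odd, and $L'=L(\Std,\frac12)$ if $m$ is even. In the latter case $s_2=\frac12$, so $L'/L_X$ is always a polynomial. Choose $p',p''\in\CH(G)$ with
\[
\lambda_X(p')=L'/L_X,\qquad\lambda_X(p'')=1/L'.
\]

\begin{lem}\label{lem_nu}
For $\Phi\in\CF(X)^K$ we have
\[
\int_{N/N\cap H}\Phi(ux_0)\psi(u)\ud u=\int\widehat\Phi(\sigma)L'(\sigma)\ud\sigma.
\]
\end{lem}

\begin{proof}
Let $w\in\GL_m$ be a permutation matrix with $wx_*=x_0$. The left side is $\nu(\rho\Phi)$, where
\[
\nu(\phi)=\int_{N_m/N_m\cap H}\phi(uw)\psi(u)\ud u
\]
is a Whittaker functional on $\CF_c$. For dominant $\lambda\in\BZ^m$, let $h_\lambda\in\CH(\GL_m)$ correspond to the irreducible character $\chi_\lambda$, and put $a=\varpi^\lambda$. The Casselman--Shalika formula \cite{CS80} gives $\nu(h_\lambda\star\phi_0)=\delta_{N_m}^{-1/2}(a)\nu(a\phi_0)$.

The element $a$ fixes $x_0$. Let $a_\pm$ be its restrictions to the eigenspaces of $x_0$ in $\BV_m$. Substitute $u\mapsto aua^{-1}$ in $\nu(a\phi_0)$. By \eqref{eq_integral} the integrand is then supported on the image of $N_m(\Fo)$, where $\psi(aua^{-1})=1$. Hence
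\[
\nu(h_\lambda\star\phi_0)=\left|\frac{\det a_+}{\det a_-}\right|^{\frac c2}\prod_{i<j}\left|\frac{a_i}{a_j}\right|^{\frac{(-1)^{j-i+1}}2}=\begin{cases}q^{\frac c2(\lambda_1-\lambda_2+\dots+\lambda_m)}&m\text{ odd},\\ q^{-\frac12(\lambda_1-\lambda_2+\dots-\lambda_m)}&m\text{ even}.\end{cases}
\]

On the other hand, for a dominant weight $\kappa$ of $\GL_{2r}$, the integral $\int\chi_\kappa(\sigma)\ud\sigma$ is $1$ if $\kappa_{2i-1}=\kappa_{2i}$ for all $i$, and $0$ otherwise. For odd $m$, the only such $\kappa$ interlacing $\lambda$ is $(\lambda_2,\lambda_2,\lambda_4,\lambda_4,\dots)$. So by the branching rule the first value above equals $\int\chi_\lambda(\sigma,q^{c/2})\ud\sigma$. For even $m$, the only such $\kappa$ obtained from $\lambda$ by adding a horizontal strip is $(\lambda_1,\lambda_1,\lambda_3,\lambda_3,\dots)$. So by Pieri's rule the second value equals $\int\chi_\lambda L'\ud\sigma$. Now write $\Phi=h\star\Phi_0$ and use \eqref{eq_hM}.
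\end{proof}

The next result is the analogue for $X$ of \cite[Proposition 2.14]{LM15}.

\begin{thm}\label{thm_unr}
For every smooth representation $\CV$ of $G$ and every $v\in\CV^K$,
\[
\Theta_N(v)=Z_X\,[p'\star v]\quad\text{in }\CV_H.
\]
\end{thm}

\begin{proof}
Fix $k\ge k_0$ with $K_k^-\subset K$. Consider two functionals on the space of all $K$-invariant functions $E$ on $X$:
\[
\vol(N_k\cap H)^{-1}\int_{N_k}E(ux_0)\psi(u)\ud u\qquad\text{and}\qquad Z_X(p'\star E)(x_0).
\]
If $E$ has compact support, apply Lemma \ref{lem_stable} to evaluation at $x_0$. It shows that the first functional is the integral in Lemma \ref{lem_nu}. By that lemma and Proposition \ref{prp_planch}, the two functionals agree on such $E$. Each involves only finitely many $K$-orbits, so they agree on all $E$.

Let $\ell$ be an $H$-invariant functional on $\CV$, and take $E(gx_0)=\ell(g^{-1}v)$. We get $\ell(\Theta_N(v))=Z_X\ell(p'\star v)$.
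\end{proof}

\begin{lem}\label{lem_omega}
For $h\in\CH(G)$ there is $\omega\in\Omega$ such that
\[
f_{W_\omega}=\lambda_X(h)\star f^\circ,\qquad\vartheta\omega=\rho(h\star p''\star\Phi_0).
\]
\end{lem}

\begin{proof}
Let $m$ be even, and take $\omega=|\det|^{-r}h_M$. Then $W_\omega=W_{h_M}$, and the first identity follows from Theorem \ref{thm_MW} and \eqref{eq_hM}. The Satake transform of $|\det|^r\omega_0$ is $L(\Std,\frac12)$ by \cite{GJ72}. So $\omega=h_M\star e\star\omega_0$, where $\widehat e(y)=\prod(1-q^{-1/2}y_i)$. Hence $\vartheta\omega=h_M\star e\star\phi_0$. By Lemma \ref{lem_cyclic} for $\GL_{2r}/\GL_r\times\GL_r$, the action on $\phi_0$ depends only on the restriction of Satake transforms to $\Sp_{2r}$. So $e\star\phi_0=p''_M\star\phi_0$, which gives the second identity.

Let $m$ be odd, and take $\omega=h_M\star\omega_0$. Then $\vartheta\omega=h_M\star\phi_0$ and $p''\star\Phi_0=\Phi_0$, so the second identity holds. A $\GL_m(\Fo)$-invariant function $\omega$ is determined by the function
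\[
\omega^\flat(g)=|\det g|^{\frac{m+c}2}\,\omega\sm{g\\0}
\]
on $\GL_{2r}$. The Iwasawa decomposition for the parabolic of type $(2r,1)$ gives $\omega^\flat=h'*\omega_0^\flat$, where $\widehat{h'}(y)=\widehat h_M(y,q^{c/2})$. Since $\omega_0^\flat$ is bi-invariant under $\GL_{2r}(\Fo)$, this equals $\omega_0^\flat*h'$. Therefore $W_\omega=W_1*h'=W_{h'}$. We conclude by Theorem \ref{thm_MW} and \eqref{eq_hM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(1)]
By Lemma \ref{lem_omega}, Definition \ref{dfn_T} and Theorem \ref{thm_unr},
\begin{align*}
\CT(\lambda_X(h)\star f^\circ)&=\tau(G_X)^{-1}\pi_*\big(\Theta_N(h\star p''\star\Phi_0)\ud x\big)\\
&=\tau(G_X)^{-1}Z_X\,\pi_*\big((h\star p'\star p''\star\Phi_0)\ud x\big).
\end{align*}
By Lemma \ref{lem_cyclic}, $p'\star p''\star\Phi_0=p_X\star\Phi_0$. So the right side is $C_X(h\star p_X)\star\BL_X^\circ$.
\end{proof}

\subsection{Matching of unit elements}

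Now let $G=\GL_m$. Let $X_k=\bigcup_{|\mu|\le k}Kx(\mu)$, and let $\|\cdot\|$ be the norm of $L^2(X)$.

\begin{lem}\label{lem_temp}
For every compact $\mathcal C\subset X\sslash H$ there is $A$ such that
\[
\int_{\pi^{-1}(\mathcal C)}|\Phi|\ud x\le Ak^A\|\Phi\|
\]
for all $k\ge1$ and all $K$-invariant $\Phi$ supported on $X_k$.
\end{lem}

\begin{proof}
We may assume $\Phi\ge0$. Write $\frac12(1+x)=\sm{P_1&P_2\\P_3&P_4}$ with respect to the eigenspaces $\BV^+\oplus\BV^-$ of $x_0$, and fix a non-zero $v\in\BV^-$. Let $\Delta(x)$ be the determinant of the vectors
\[
P_2P_4^iv\quad(0\le i<r),\qquad P_4^iv\quad(0\le i<m-r).
\]
It is not identically zero, as one sees on $H$-conjugates of generic sums of blocks of size at most two. If $\Delta(x)\ne0$, these vectors are bases of $\BV^+$ and $\BV^-$. We have $P_2P_4=(1-P_1)P_2$ and $P_3P_2=P_4(1-P_4)$. So in these bases $1-P_1$ and $P_4$ are companion matrices, and all entries of $x$ are polynomials in $\pi(x)$.

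Consequently there is a compact $K$-stable set, with characteristic function $\Psi$, such that the following holds. If $x\in\pi^{-1}(\mathcal C)$ and $\Delta(x)\ne0$, then $\Psi(g_xx)=1$ for some $g_x\in H$, where the entries of $g_x^{\pm1}$ are fixed polynomials in $x$ and $\Delta(x)^{-1}$.

The translates of $\Delta$ span a finite-dimensional representation of $G$. So for $|\mu|\le k$, the function $g\mapsto\Delta(gx(\mu))$ on $K$ is a regular function of bounded degree, with supremum at least $q^{-O(k)}$. For such functions, the set where the absolute value is less than $\varepsilon$ times the supremum has volume $O(\varepsilon^a)$, for a fixed $a>0$. Also $\vol(X_k)\le q^{O(k)}$. Hence for a suitable constant $A_1$, the set of $x\in X_k$ with $|\Delta(x)|<q^{-A_1k}$ has bounded volume. By Cauchy--Schwarz it contributes $O(\|\Phi\|)$.

For the remaining $x$, the element $g_x$ lies in the set $H_k$ of $g\in H$ such that the entries of $g^{\pm1}$ are bounded by $q^{A_2k}$, for some constant $A_2$. Their contribution is therefore at most
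\[
\int_{H_k}\langle g\Phi,\Psi\rangle\ud g\le\|\Phi\|\,\|\Psi\|\int_{H_k}\Xi(g)\ud g,
\]
where $\Xi$ is the Harish-Chandra function of $G$. The inequality holds because, by Proposition \ref{prp_planch}, the spectrum of $L^2(X)^K$ consists of the parameters $\Fc(\sigma)$ with $\sigma$ unitary, and these are tempered when $n=m$.

Apply the Cartan decomposition of $H$ and the usual bound for $\Xi$. The last integral grows polynomially in $k$, provided that
\[
\sum_{\alpha\text{ in }\Fh}|\langle\alpha,\lambda\rangle|\le\sum_{\alpha\text{ in }\Fq}|\langle\alpha,\lambda\rangle|\qquad(\lambda\in\BZ^m).
\]
Both sides are linear on Weyl chambers, so we may take $\lambda\in\{0,1\}^m$. Suppose $\lambda$ has $i$ ones on $\BV^+$ and $j$ ones on $\BV^-$. Then the right side minus the left side is $2(i-j)(i-j+d)$. This is non-negative because $d\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(2)]
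Let $\Phi^{(j)}\in\CF(X)^K$ have transform $\lambda_X(h)L_j/L_X$. By part (1),
\[
\CT\big((\lambda_X(h)L_j)\star f^\circ\big)=C_X\tau(X)^{-1}\pi_*(\Phi^{(j)}\ud x).
\]
By Lemma \ref{lem_cyclic}, $\Phi^{(j)}$ is supported on $X_{2j+O(1)}$. For unitary $\sigma$, $|L_j(\sigma)|$ is bounded by $q^{-j/2}$ times a polynomial in $j$. By Proposition \ref{prp_planch}, the same holds for $\|\Phi^{(j)}\|$, and $\sum_j\Phi^{(j)}=h\star\Phi_0$ in $L^2(X)$. By Lemma \ref{lem_temp}, this series converges absolutely in $L^1(\pi^{-1}(\mathcal C))$ for every compact $\mathcal C$. Pushing forward by $\pi$ gives the assertion.
\end{proof}

\end{document}
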